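\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ent}{\mathsf H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The singularity probability of random regular graphs\\ of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the adjacency matrix $A_n$ of a uniformly random simple
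$d$-regular graph on $n$ vertices satisfies
\begin{align*}
 c\binom{n-1}{d}^{-1}\le \PP(A_n\text{ is singular})\le\binom{n-1}{d}^{-c}
\end{align*}
for all $3\le d\le n-4$ with $nd$ even, where $c>0$ is absolute and $n$
is large. The range of degrees is best possible, and the exponent is
optimal up to the value of $c$. The probability of corank at least $k$
is at most $\binom{n-1}{d}^{-ck}$ for every $k$.
\end{abstract}

\maketitle

\section{Introduction}
Choose $G_{n,d}$ uniformly among the simple $d$-regular graphs with
vertex set $[n]$, and write $A_n$ for its adjacency matrix. The degree
may depend on $n$ in any way, subject to
\begin{equation}\label{eq:range}
 3\le d\le n-4,\qquad nd\in2\ZZ.
\end{equation}

\begin{theorem}\label{thm:main}
There are absolute constants $c_{\ref{thm:main}}>0$ and
$n_{\ref{thm:main}}$ such that, under \eqref{eq:range} and for
$n\ge n_{\ref{thm:main}}$,
\begin{align*}
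 c_{\ref{thm:main}}\binom{n-1}{d}^{-1}\le\PP(A_n\text{ is singular})
 \le\binom{n-1}{d}^{-c_{\ref{thm:main}}}.
\end{align*}
\end{theorem}

For $d\le n/2$ the probability is therefore
$\exp(-\Theta(d\log(n/d)))$. No further degree can be added to
\eqref{eq:range}. The matrix is always singular for $d\in\{0,n-2\}$ and
never singular for $d\in\{1,n-1\}$. For $d\in\{2,n-3\}$ it is singular
with probability tending to one, since a random $2$-regular graph is
likely to have cycles of lengths divisible by four and by three.
The upper bound is a case of the next statement.

\begin{theorem}\label{thm:corank}
There is an absolute constant $c_{\ref{thm:corank}}>0$ such that, under
\eqref{eq:range} and for large $n$, all integers $k\ge1$ and
$\lambda\notin\{d,d-n\}$ satisfy
\begin{align*}
 \PP\bigl(\corank(A_n-\lambda I)\ge k\bigr)
 \le\binom{n-1}{d}^{-c_{\ref{thm:corank}}k}.
\end{align*}
\end{theorem}

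This in turn follows from a first moment bound modulo a very large prime.

\begin{theorem}\label{thm:moment}
There are absolute constants $\kappa_{\ref{thm:moment}}>0$,
$q_{\ref{thm:moment}}$ and $C_{\ref{thm:moment}}$ with the following
property. If $n$ is large, $3\le d\le(n-1)/2$, $nd$ is even, and $q$ is
a prime with
$q_{\ref{thm:moment}}\le q\le((n-1)/d)^{\kappa_{\ref{thm:moment}}d}$, then
\begin{align*}
 \EE\,|\{v\in\FF_q^n:A_nv=\lambda v\}|\le C_{\ref{thm:moment}}
 \qquad\text{for every integer }\lambda\not\equiv d\pmod q.
\end{align*}
\end{theorem}

For sign matrices with independent entries, the first exponential
singularity bound is due to Kahn, Koml\'os and Szemer\'edi \cite{KKS}.
Tikhomirov \cite{Tik} found the sharp rate, and Hu, Song and Wu
\cite{HSW} the exact asymptotics. Hunter, Kwan, Sauermann and Sawhney
\cite{HKSS} bounded the probability of corank $k$ by $e^{-cnk}$ for all
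$k$. For symmetric matrices with independent upper entries, Campos,
Jenssen, Michelen and Sahasrabudhe \cite{CJMS} proved exponential decay.
Liang, Yu and Yu \cite{LYY} extended this to all coranks and to general
entries, and the sharp rate for uniform signs is obtained in the preprint
\cite{OAI}. For dense regular digraphs, exponential bounds were given by
Jain, Sah and Sawhney \cite{JSS}, and large corank is treated in
\cite{LYY2}.

Costello and Vu conjectured that a random regular graph of degree at least
three is nonsingular with high probability; see \cite[Section~10]{CV} and
\cite[Conjecture~5.1]{Vu}. For fixed $d$ this was proved by Huang
\cite{Huang} and by M\'esz\'aros \cite{Mes}; see also \cite{NW}. Huang's
bound is $n^{-\mathfrak d}$ with an explicit $\mathfrak d\le1/8$. Bulk
universality has been established for $d\gg(\log n)^{24}$ by Bourgade and
Huang \cite{BH} and for fixed $d$ in \cite{HHW,OAI2}; such results describe
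limiting local statistics and do not give exponential probabilities. The
closest earlier work is that of Song, Wang, Yin and Yu \cite{SWYY}, who
proved the bound $e^{-c(\delta)n}$ when
$\delta(n-1)\le d\le(1-\delta)(n-1)$ with $\delta>0$ fixed.
Theorem~\ref{thm:main} removes this restriction and gives the correct
order $c(\delta)\asymp\delta\log(1/\delta)$. It also confirms the
conjecture of Costello and Vu at every degree where it can hold. We do not
determine the best constant in the exponent. One expects
$\binom{n-1}{d}^{-1+o(1)}$ when $\min(d,n-d)\to\infty$, and this is not
proved here.

Counting kernel vectors modulo a prime is the approach of
\cite{Huang,Mes}. Section~\ref{sec:count} adapts the row replacement
argument of \cite{KKS,HKSS} to $\FF_q$, and applies it to a bipartite block
as in \cite{CJMS}. The use of sumset growth for Fourier level sets goes
back to Hal\'asz \cite{Hal}. Fingerprints and containers were brought to
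the symmetric singularity problem by Campos, Mattos, Morris and Morrison
\cite{CMMM}. The conditioning step in Section~\ref{sec:high} is the pinning
argument of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}, and
the Cauchy integral for fixed degrees is that of McKay and Wormald
\cite{MW1}. The new step is to choose the contour separately for each
Fourier frequency, with radii that match the cost of describing it.

\subsection{Notation}
Until Section~\ref{sec:end} we assume $3\le d\le(n-1)/2$, and put
\begin{align*}
 p:=\frac d{n-1},\qquad b:=\frac1p\ge2,\qquad
 \Delta:=\frac{p(1-p)n^2}{2}\in[nd/4,\,nd].
\end{align*}
The law of the binomial random graph with edge probability $p$ is $\PP_p$.
For $\theta\in\TT=\mathbb R/\ZZ$, let $e(\theta)=e^{2\pi i\theta}$ and
$\omega(\theta)=1-\cos2\pi\theta$. The function $\sqrt\omega$ is
subadditive, and
$8\|\theta\|_\TT^2\le\omega(\theta)\le20\|\theta\|_\TT^2$. The symbol
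$\avg$ denotes a uniform average, whose indices range independently over
$[n]$ unless stated otherwise. We write $\ell T$ for the $\ell$-fold sumset
of $T$, $x_+=\max(x,0)$, and $\Ent$ for Shannon entropy. Logarithms are
natural unless a base is shown. The letters $c,C$ denote positive absolute
constants that may change between lines, and $n$ is always large.

Throughout, $q\ge256$ is prime and $r\ge1$ is an integer. Set $Q=q^r$ and
$\Gamma=\FF_q^r\times\FF_q^r$, so that $|\Gamma|=Q^2$. This group carries
the symmetric nondegenerate pairing
\begin{align*}
 \ip{(v,\xi)}{(v',\xi')}:=\frac{v\cdot\xi'+v'\cdot\xi}{q}\in\TT.
\end{align*}
For $r=1$, a subgroup on which the pairing vanishes lies in one of the two
coordinate axes. Let $\mathcal S_f\subseteq\FF_q^n$ be the set of vectors
that are constant outside some set of at most $f$ coordinates. For $r=1$ we
identify $z\in\Gamma^n$ with a pair $(v,\xi)$ of vectors in $\FF_q^n$, and
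put
\begin{align*}
 \mathcal N_f:=\{(v,\xi):v\notin\mathcal S_f,\ \xi\notin\mathcal S_f\}.
\end{align*}

\section{Proof overview}
A rational kernel vector gives $q$ kernel vectors modulo $q$. A bounded
first moment for a prime of size $b^{\kappa d}$ thus suffices. The steps
are
\begin{align*}
 \PP(A_n\text{ is singular})&\longrightarrow\EE|\ker_{\FF_q}A_n|
 \longrightarrow\textstyle\sum_zW(z)\\
 &\longrightarrow\text{count of a fingerprint}
 \longrightarrow\text{containers and radii}.
\end{align*}
Here $z$ is a configuration of $n$ points in $\FF_q^2$, and $W(z)$ is the
modulus of a Fourier coefficient of $G_{n,d}$. The sum has $q^{2n}$ terms
and we need a bound of order $q^n$. On average, each point may therefore be
allowed $q$ of its $q^2$ values.

We first reveal a short initial segment of $z$, the fingerprint, and use it
to predict the other points. A point with about $qe^u$ plausible values is
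given the radius $e^{u/d}$ in a Cauchy integral for $W(z)$. This gains
exactly the excess factor $e^u$. Parseval's identity shows that the
integrand remains small, because two sets on which the pairing is biased
cannot both be much larger than $q$. The radii can be as large as a power
of $b$, which is the source of the factor $\log(n/d)$ in the exponent.
Section~\ref{sec:count} counts the fingerprints themselves through the
corank of a matrix with independent entries.

These steps lose a factor $C^n$. In Section~\ref{sec:containers}, Kneser's
theorem recovers an arbitrarily large exponential factor unless $v$ or
$\xi$ is almost constant. Those terms contain the main contribution, and we
sum them before taking absolute values. The bound with loss $C^n$ also
holds for higher moments of the kernel size. Section~\ref{sec:sparse}
combines it with H\"older's inequality to count the almost constant kernel
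vectors. For bounded degrees a simpler version of the contour argument has
no exponential loss; it is given in Section~\ref{sec:bounded}. Routine
facts on regular graphs are collected in the appendix.

\section{Reduction to a Fourier sum}
For $z\in\Gamma^n$, define the weight and the energy of $z$ by
\begin{align*}
 W(z):=\Bigl|\EE\,e\Bigl(\sum_{ij\in E(G_{n,d})}\ip{z_i}{z_j}\Bigr)\Bigr|,
 \qquad
 t(z):=\avg_{i,i',j,j'}\omega\bigl(\ip{z_i-z_{i'}}{z_j-z_{j'}}\bigr).
\end{align*}
Both are invariant under permutations of the coordinates. Fix an integer
$\lambda$, let $\mathcal K$ be the kernel of $A_n-\lambda I$ over $\FF_q$,
and put $N=|\mathcal K|$.

\subsection{Moments of the kernel}
\begin{proposition}\label{prop:reduction}
For every $r\ge1$,
\begin{align}\label{eq:moments}
 \EE N^r\le Q^{-n}\sum_{z\in\Gamma^n}W(z).
\end{align}
For $r=1$ and $f\le n/5$,
\begin{align}\label{eq:first}
 \EE N\le1+2\,\EE|\mathcal K\cap\mathcal S_f|
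       +q^{-n}\sum_{z\in\mathcal N_f}W(z).
\end{align}
The same holds for any random multigraph in place of $G_{n,d}$, if a loop
contributes $2$ to the diagonal of the adjacency matrix.
\end{proposition}

\begin{proof}
Let $r=1$ and $\phi(v,\xi)=\EE\,e(\xi^T(A_n-\lambda I)v/q)$. Then $\phi$ is
symmetric, $|\phi|=W$, and
$\sum_\xi\phi(v,\xi)=q^n\PP(v\in\mathcal K)$. Summing over $v$ gives
\eqref{eq:moments}. The same computation with $r$-tuples of vectors gives
it for general $r$. By inclusion and exclusion,
\begin{align*}
 q^n\EE N=2\sum_{v\in\mathcal S_f}\sum_\xi\phi(v,\xi)
 -\sum_{v,\xi\in\mathcal S_f}\phi(v,\xi)+\sum_{\mathcal N_f}\phi(v,\xi).
\end{align*}
Finally, $|\mathcal S_f|^2\le4^nq^{2f+2}\le q^n$.
\end{proof}

\subsection{A contour bound}
Given $z\in\Gamma^n$ and phases $a\in\TT^n$, set
\begin{align*}
 \theta_{ij}:=\ip{z_i}{z_j}+a_i+a_j,\qquad
 \mathcal E(a):=\avg_{i,j}\omega(\theta_{ij}).
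\end{align*}
Since
$\ip{z_i-z_{i'}}{z_j-z_{j'}}=\theta_{ij}-\theta_{ij'}-\theta_{i'j}+\theta_{i'j'}$,
\begin{align}\label{eq:energy}
 t(z)\le16\,\mathcal E(a)\qquad(a\in\TT^n).
\end{align}

\begin{lemma}\label{lem:contour}
Let $z\in\Gamma^n$, $\eta\in\mathbb R$ and $0<\rho_i\le\sqrt b$ for
$i\in[n]$. Suppose that, for all $a\in\TT^n$,
\begin{align*}
 \mathcal F(a):=\avg_{i,j}\bigl[1-\rho_i\rho_j\cos2\pi\theta_{ij}
          -p(\rho_i^2\rho_j^2-1)_+\bigr]\ge\tfrac14\mathcal E(a)+\eta.
\end{align*}
Then
\begin{align*}
 W(z)\le C^n\exp\Bigl(-\Delta\Bigl(\frac{t(z)}{128}+\eta\Bigr)\Bigr)
        \prod_{i=1}^n\rho_i^{-d}.
\end{align*}
\end{lemma}

\begin{proof}
The coefficient of $y_1^d\cdots y_n^d$ in
$\prod_{i<j}(1-p+p\,y_iy_je(\ip{z_i}{z_j}))$ has modulus
$\PP_p(d\text{-regular})W(z)$. By \eqref{eq:regular},
$\PP_p(d\text{-regular})\ge(c/\sqrt d)^n$. Cauchy's formula with
$y_i=\rho_ie(a_i)$ gives
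\begin{align*}
 W(z)\le(C\sqrt d)^n\prod_i\rho_i^{-d}
 \int_{\TT^n}\prod_{i<j}|1-p+p\rho_i\rho_je(\theta_{ij})|\,da.
\end{align*}
We have
$|1-p+p\rho e(\theta)|^2=1-2p(1-p)(1-\rho\cos2\pi\theta)+p^2(\rho^2-1)$.
As $p\le1/2$, it follows that
\begin{align*}
 \log|1-p+p\rho e(\theta)|
 \le-p(1-p)\bigl[1-\rho\cos2\pi\theta-p(\rho^2-1)_+\bigr].
\end{align*}
Each diagonal term of $\mathcal F$ is at most $1+b$, so the integrand is at
most $\exp(n-\Delta\mathcal F(a))$. By \eqref{eq:energy},
$\mathcal F(a)\ge t(z)/128+\eta+\mathcal E(a)/8$. Jensen's inequality gives
\begin{align*}
 \int_{\TT^n}e^{-\Delta\mathcal E(a)/8}\,da
 \le\avg_j\int_{\TT^n}\exp\Bigl(-\frac d{32}\sum_{i\ne j}\omega(\theta_{ij})\Bigr)da
 \le(C/\sqrt d)^{n-1},
\end{align*}
where we integrated first over the $a_i$ with $i\ne j$. This proves the lemma.
\end{proof}

\section{Counting fingerprints}\label{sec:count}
Put $\sigma=10\cdot36^2$. For $k=2s+2$ and $w\in\Gamma^k$, let
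\begin{align*}
 \Phi(w):=\sigma\sum_{i,j=1}^s\omega\bigl(\ip{w_i-w_{k-1}}{w_{s+j}-w_k}\bigr).
\end{align*}
Each summand involves four distinct indices. Hence, if the coordinates of a
fixed $z\in\Gamma^n$ are permuted uniformly at random,
\begin{align}\label{eq:Phi mean}
 \EE\,\Phi(z_1,\dots,z_k)\le\sigma k^2t(z).
\end{align}

\begin{theorem}\label{thm:count}
If $k=2s+2$ and $s\ge8r\log_2Q$, then
$\sum_{w\in\Gamma^k}e^{-\Phi(w)}\le C^kQ^{k+2}$.
\end{theorem}

For $\beta>0$, the difference of two independent Poisson variables of mean
$\beta/2$ has characteristic function $e^{-\beta\omega(\theta)}$. Let
$\pi_\beta$ be the law on $\FF_q^s$ of a vector of $s$ independent such
differences. A subspace $U\subseteq\FF_q^s$ of codimension $h$ has mass
\begin{align}\label{eq:mass}
 \pi_\beta(U)=q^{-h}\sum_{\xi\in U^\perp}
             \exp\Bigl(-\beta\sum_{i=1}^s\omega(\xi_i/q)\Bigr).
\end{align}
For $\beta\ge4$, Fourier inversion bounds every atom of one coordinate by
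$q^{-1}+\sqrt{\pi/32}<1/2$. On $U$, some $h$ coordinates are determined by
the others, so
\begin{align}\label{eq:Odlyzko}
 \pi_\beta(U)\le2^{-h}\qquad(\beta\ge4).
\end{align}

\subsection{Relative anti-concentration}
The next lemma is a finite field analogue of the comparison in
\cite[Proposition~2.1]{HKSS}.

\begin{lemma}\label{lem:relative}
If $U\subseteq\FF_q^s$ has codimension $h$, then
$\pi_\sigma(U)\le2^{-h}\pi_4(U)+(2/\sqrt q)^h$.
\end{lemma}

\begin{proof}
We first show that every subset $A$ of a box in $\ZZ^h$ with $q$ points on
each side satisfies
\begin{align}\label{eq:growth}
 |A|\le\ell^{-h/2}|\ell A|+2^hq^{h/2}.
\end{align}
We use compressions, as in \cite{BL,GT}. Translate the box to
$\{0,\dots,q-1\}^h$, fix an axis, and replace the intersection of $A$ with
each line parallel to it by an initial segment of the same size. This does
not increase $|\ell A|$, because
$|A_1+\dots+A_\ell|\ge\sum|A_i|-\ell+1$ for nonempty finite
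$A_i\subset\ZZ$, with equality for initial segments. After finitely many
such steps $A$ is a down-set, and then so is $\ell A$. The points
$\ell x-y$, with $x\in A$, $\supp y\subseteq\supp x$ and $0\le y_i<\ell$,
are distinct and belong to $\ell A$. Thus
$|\ell A|\ge\sum_{x\in A}\ell^{|\supp x|}$. At most $2^hq^{h/2}$ points of
the box have support smaller than $h/2$, which proves \eqref{eq:growth}.

Choose $I\subseteq[s]$ such that restriction to $I$ maps $U^\perp$
bijectively onto $\FF_q^I$. For $x\in\ZZ^I$, let $\xi(x)\in U^\perp$ be the
vector congruent to $x$ on $I$, and put
\begin{align*}
 \psi(x):=\sum_{i\in I}(x_i/q)^2+\sum_{i\notin I}\|\xi_i(x)/q\|_\TT^2,
 \qquad \mathcal B:=\ZZ^I\cap(-q/2,q/2)^I.
\end{align*}
The function $\sqrt\psi$ is subadditive on $\ZZ^I$, and
$\psi(x)=\sum_{i\le s}\|\xi_i(x)/q\|_\TT^2$ on $\mathcal B$. Apply
\eqref{eq:growth} with $\ell=36$ to $\{x\in\mathcal B:\psi(x)\le u\}$,
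whose $\ell$-fold sumset lies in $\{\psi\le\ell^2u\}$. Integration against
$8\sigma e^{-8\sigma u}\,du$, together with \eqref{eq:mass}, gives
\begin{align*}
 q^h\pi_\sigma(U)\le\sum_{x\in\mathcal B}e^{-8\sigma\psi(x)}
 \le6^{-h}\sum_{x\in\ZZ^I}e^{-80\psi(x)}+2^hq^{h/2}.
\end{align*}
For $|\theta|\le1/2$ we have
$\sum_{j\in\ZZ}e^{-80(\theta+j)^2}\le3e^{-80\theta^2}$. The last sum is
therefore at most
$3^h\sum_{x\in\mathcal B}e^{-80\psi(x)}\le3^hq^h\pi_4(U)$.
\end{proof}

\subsection{The corank of an auxiliary matrix}
\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $M$ be an $s\times s$ matrix over $\FF_q$ with independent rows of law
$\pi_\sigma$. Taking the differences $w_i-w_{k-1}$ and $w_{s+j}-w_k$ as new
variables, we obtain
\begin{align*}
 \sum_we^{-\Phi(w)}
 =|\Gamma|^2\sum_{x,y\in\Gamma^s}\EE\,e\Bigl(\sum_{i,j}M_{ij}\ip{x_i}{y_j}\Bigr)
 =Q^{k+2}\,\EE\,q^{2r\corank M}.
\end{align*}
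Fix $h\ge1$ and let $\gamma_h=\max(2^{-s/4},q^{-h/4})$. Call a subspace $U$
of codimension $h$ thin if $\pi_\sigma(U)\le\gamma_h$. If the row space of
$M$ has codimension $h$ and is thin, then $s-h$ rows span it and the other
$h$ rows fall in it. This has probability at most $2^s\gamma_h^h$.

Suppose that $U$ is not thin. Then $h<s/4$ by \eqref{eq:Odlyzko}. Since
$q^{-h/4}\ge2(2/\sqrt q)^h$, Lemma~\ref{lem:relative} gives
$\pi_4(U)\ge2^{h-1}\pi_\sigma(U)>2^{-s/4}$. Independently of $M$, sample
$s'=\lfloor s/2\rfloor$ independent rows of law $\pi_4$, forming a matrix
$M'$. By \eqref{eq:Odlyzko}, they are linearly independent elements of $U$
with probability at least
$(\pi_4(U)-2^{-s/2})^{s'}\ge(\pi_4(U)/2)^{s'}$. If in addition the rows of
$M$ span $U$, then some set $I$ of $s-h-s'$ rows of $M$ completes $M'$ to a
basis of $U$, and the other rows lie in $U$. Consequently,
\begin{align*}
 \PP(M\text{ spans }U)\,(\pi_4(U)/2)^{s'}
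 \le\pi_\sigma(U)^{s'}\sum_I\PP(M'\text{ and }M_I\text{ span }U).
\end{align*}
For fixed $I$, the events on the right are disjoint for distinct $U$.
Summing over $U$ yields
\begin{align*}
 \PP(\corank M=h)\le2^s\gamma_h^h+2^s2^{(2-h)s'}.
\end{align*}
The assumption on $s$ gives $q^{2r}\le2^{s/4}\le2^{s'}$ and
$q^{h(2r-h/4)}\le q^{4r^2}\le2^s$. Thus
$q^{2rh}\PP(\corank M=h)\le2\cdot4^s$ for every $h\ge1$, and the theorem
follows.
\end{proof}

\section{Containers}\label{sec:containers}
Let $\varepsilon>0$ be a small absolute constant. Each of the finitely many
conditions imposed on it below involves only absolute constants. Assume
$Q\le b^{\kappa d}$, and set
\begin{align*}
 \Lambda:=Q^{4/d}\le b^{4\kappa},\qquad\alpha:=\varepsilon/\Lambda,\qquad
 m:=4\bigl\lceil\tfrac14r\alpha^{-40}\log Q\bigr\rceil,\qquad J:=[m].
\end{align*}
There is $\kappa(r)>0$ such that, for $\kappa\le\kappa(r)$,
\begin{align}\label{eq:parameters}
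 \Lambda\le b,\qquad p(\Lambda^2-1)\le\alpha^4,\qquad
 m\le\alpha^{20}n,\qquad m^2\le\varepsilon nd.
\end{align}
Indeed, up to factors depending on $r$ and $\varepsilon$, the ratios of the
two sides of the last three inequalities are at most
$(b^{8\kappa}-1)b^{16\kappa-1}$, $\kappa b^{240\kappa-1}\log b$ and
$\kappa^2b^{320\kappa-1}\log^2b$. These tend to zero with $\kappa$,
uniformly in $b\ge2$. We assume \eqref{eq:parameters} in this section and
the next. Then $Q\le e^n$, and Theorem~\ref{thm:count} applies to every
even $k\ge m$.

For $z\in\Gamma^n$ and $x\in\Gamma$, let
\begin{align*}
 \widehat\mu_J(x):=\avg_{j\in J}e(\ip x{z_j}),\qquad
 \|x\|_J^2:=1-|\widehat\mu_J(x)|^2
          =\avg_{j,j'\in J}\omega(\ip x{z_j-z_{j'}}).
\end{align*}
We define $\widehat\mu(x)$ and $\|x\|$ in the same way with $[n]$ in place
of $J$. The function $\|\cdot\|_J$ is even and subadditive, and
$t(z)=\avg_{i,i'}\|z_i-z_{i'}\|^2$.

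\begin{definition}
A configuration $z\in\Gamma^n$ is well ordered if
\begin{gather*}
 \max_{x\in\Gamma}|\widehat\mu_J(x)-\widehat\mu(x)|\le\alpha,\\
 \avg_{i,i'}\|z_i-z_{i'}\|_J^2\le100\,t(z),\qquad
 \Phi(z_J)\le100\,\sigma m^2t(z).
\end{gather*}
\end{definition}

\begin{lemma}\label{lem:ordering}
A uniformly random permutation of the coordinates of any $z\in\Gamma^n$ is
well ordered with probability at least $0.97$.
\end{lemma}

\begin{proof}
Apply Hoeffding's inequality for sampling without replacement
\cite[Section~6]{Hoe} to real and imaginary parts. The first condition
fails with probability at most $4Q^2e^{-m\alpha^2/8}\le0.01$. For fixed
$x$, the mean of $\|x\|_J^2$ is
$\frac{m-1}m\frac n{n-1}\|x\|^2\le\|x\|^2$. Markov's inequality and
\eqref{eq:Phi mean} handle the other two conditions.
\end{proof}

For a nonempty set $Y=-Y\subseteq\Gamma$, put
$g_Y(y)=\avg_{x\in Y}e(\ip xy)\in[-1,1]$ and
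$\Spec_\delta(Y)=\{y:g_Y(y)\ge\delta\}$. Parseval's identity and a direct
expansion give
\begin{align}\label{eq:Parseval}
 |Y|\,|\Spec_\delta(Y)|\le\delta^{-2}Q^2,\qquad
 \avg_{i,i'}g_Y(z_i-z_{i'})=\avg_{x\in Y}|\widehat\mu(x)|^2.
\end{align}
Let $S=\{x\in\Gamma:\|x\|_J\le10^{-2}\}$. We call $X\subseteq S$ a
\emph{container} for $z$ if $|X||S|\le4Q^2$ and $z_i-z_{i'}\in X$ for at
least $99\%$ of the pairs $(i,i')\in[n]^2$.

\begin{lemma}\label{lem:container}
\textup{(i)} There is a set $X_0$, determined by $z_J$ and of size at most
$2Q$, which is a container whenever $z$ is well ordered and
$t(z)\le10^{-9}$.

\textup{(ii)} For every $L\ge1$ there is $K=K(L)$ with the following
property. If $r=1$, $d\ge500K$ and $q\ge e^L$, there is a set $X_L$,
determined by $z_J$ and of size at most $qe^{-L}$, which is a container
whenever $z\in\mathcal N_{Kb}$ is well ordered and $t(z)<L/d$.
\end{lemma}

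\begin{proof}
Put $S^*=\Spec_{1/2}(S)$, so that $|S||S^*|\le4Q^2$. If $z$ is well
ordered, then
\begin{align}\label{eq:S}
 |\widehat\mu(x)|^2\ge1-10^{-4}-2\alpha\ge1-2\cdot10^{-4}\qquad(x\in S).
\end{align}
By \eqref{eq:Parseval}, the proportion of differences $z_i-z_{i'}$ outside
$S^*$ is at most $4\cdot10^{-4}$. For $\ell\ge1$ let
$T=\{x:\|x\|_J\le10^{-2}/\ell\}$. Then $0\in T$ and $\ell T\subseteq S$. By
Markov's inequality, the proportion of differences outside $T$ is at most
$10^6\ell^2t(z)$. With $\ell=1$, this proves (i) for $X_0=S\cap S^*$.

For (ii), take $\ell=\lceil8e^{2L}\rceil$ and $K=2\cdot10^6\ell^2L$. The
proportion of differences outside $T$ is now less than
$K/(2d)\le10^{-3}$. Let $\Sigma$ be the stabilizer of $\ell T$ in $\Gamma$.
Kneser's theorem \cite{Kne} states that
$|\ell T|\ge\ell|T+\Sigma|-(\ell-1)|\Sigma|$.

If $T\not\subseteq\Sigma$, then $|T+\Sigma|\ge2|\Sigma|$, and so
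$|S|\ge\ell|T|/2$. We take $X_L=T\cap S^*$, which satisfies
$|X_L|^2\le|T||S^*|\le8q^2/\ell$.

If $T\subseteq\Sigma$, we take $X_L=\{0\}$. In this case
$\Sigma=\ell T\subseteq S$. Since $z\in\mathcal N_{Kb}$, each coordinate
axis misses a proportion at least $Kb/n\ge K/(2d)$ of the differences.
Hence $T$ lies in neither axis, and $\Sigma\cap\Sigma^\perp=\{0\}$. The
function $g_\Sigma$ is the indicator of $\Sigma^\perp$. By
\eqref{eq:Parseval} and \eqref{eq:S}, the proportion of differences outside
$\Sigma^\perp$ is at most $2\cdot10^{-4}$. More than $99\%$ of the
differences thus lie in $T\cap\Sigma^\perp=\{0\}$.
\end{proof}

\section{The Fourier sum}
\begin{theorem}\label{thm:sum}
There are absolute constants $C_{\ref{thm:sum}},c_{\ref{thm:sum}}>0$ such
that the following holds for $8\le d\le(n-1)/2$ and
$Q\le b^{\kappa(r)d}$. Let $\mathcal Z$ be one of the sets
\begin{enumerate}
\item[(i)] $\{z\in\Gamma^n:t(z)\ge L/d\}$, where $L\ge0$;
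\item[(ii)] $\{z\in\mathcal N_{Kb}:t(z)<L/d\}$, where $r=1$, $L\ge7$,
$K=K(L)$, $d\ge500K$ and $q\ge e^L$.
\end{enumerate}
Then
\begin{align}\label{eq:sum}
 \sum_{z\in\mathcal Z}W(z)\le
 Q^n\exp\bigl((C_{\ref{thm:sum}}-c_{\ref{thm:sum}}L)n\bigr).
\end{align}
\end{theorem}

We split $\mathcal Z$ into the permutation invariant sets
\begin{align*}
 \mathcal Z_1:=\{z\in\mathcal Z:t(z)+1/d\ge\alpha^3\},\qquad
 \mathcal Z_2:=\mathcal Z\setminus\mathcal Z_1,
\end{align*}
and prove \eqref{eq:sum} for each. On $\mathcal Z_1$ we can afford an
additive error $\alpha^4$ in Lemma~\ref{lem:contour}. On $\mathcal Z_2$ the
errors must be proportional to the energy, but only few points are
exceptional.

\subsection{Large energy or small degree}\label{sec:high}
\begin{proof}[Proof of \eqref{eq:sum} for $\mathcal Z_1$]
We may assume that $Z:=\sum_{\mathcal Z_1}W$ is positive. In this proof $z$
is random, with law $W\mathbf1_{\mathcal Z_1}/Z$. Its coordinates are
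exchangeable, and
\begin{align}\label{eq:Gibbs}
 \log Z=\Ent(z)+\EE\log W(z).
\end{align}

\emph{The fingerprint.}
The entropies $h_j=\Ent(z_{j+1}\mid z_1,\dots,z_j)$ are nonincreasing and
lie in $[0,2\log Q]$. Some $k\in\{m,m+4,\dots,2m-4\}$ therefore has
$h_k-h_{k+4}\le8(\log Q)/m$. Let $\nu$ be the conditional law of $z_n$
given $z_{[k]}$. Consider the conditional law of four distinct coordinates
outside $[k]$. Its expected relative entropy with respect to
$\nu^{\otimes4}$ is
\begin{align*}
 4h_k-(h_k+\dots+h_{k+3})\le24(\log Q)/m\le24\alpha^{40}.
\end{align*}
By Pinsker's inequality, the expected total variation distance between the
two laws is at most $4\alpha^{20}$.

Define $u:\Gamma\to\ZZ$, which depends on $z_{[k]}$, by
\begin{align*}
 u(x):=\bigl\lceil\min\{\log Q,\,-\log(Q\nu(x))\}\bigr\rceil.
\end{align*}
Then
\begin{align}\label{eq:u}
 u(x)\le2\log Q,\qquad\nu(x)\le e^{1-u(x)}/Q,\qquad
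 \sum_{x\in\Gamma}e^{-u(x)}\le2Q.
\end{align}
Set $u_i=u(z_i)$ for $i>k$ and $u_i=0$ for $i\le k$. For a random variable
$w$ in a finite set and any function $\varphi$, Gibbs' inequality gives
$\Ent(w)\le\EE\varphi(w)+\log\sum e^{-\varphi}$. Apply it to $z_{[k]}$ with
$\varphi=\Phi$, and conditionally to each later coordinate with
$\varphi=u$. Theorem~\ref{thm:count}, \eqref{eq:Phi mean} and
\eqref{eq:parameters} show that
\begin{align}\label{eq:entropy}
 \Ent(z)\le n\log Q+Cn+\frac{\Delta}{512}\EE t(z)+\sum_i\EE u_i.
\end{align}

\emph{The radii.}
Take $\rho_i=e^{u_i/d}\le\sqrt\Lambda$, and put
$R(i,j)=(\rho_i\rho_j-1)_+e(\ip{z_i}{z_j})$. For a kernel $R$ on a finite
probability space, let
\begin{align*}
 \|R\|_\square^4:=\EE_{x,x'}\bigl|\EE_yR(x,y)\overline{R(x',y)}\bigr|^2.
\end{align*}
Thus $\|R\|_\square$ is the Schatten $4$-norm of the associated operator.
With uniform measure on $[n]$, two applications of Cauchy--Schwarz give
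$|\avg_{i,j}R(i,j)e(a_i+a_j)|\le\|R\|_\square$ for all $a$. If
$0<\rho\le1$, then $1-\rho\cos2\pi\theta$ is at least $1-\rho$ and at least
$\omega(\theta)/2$. If $\rho\ge1$, it equals
$\omega(\theta)-(\rho-1)\cos2\pi\theta$. Hence Lemma~\ref{lem:contour}
applies with
\begin{align}\label{eq:eta}
 \eta=\tfrac12\Psi-\|R\|_\square-\alpha^4,\qquad
 \Psi:=\avg_{i,j}(1-\rho_i\rho_j)_+.
\end{align}

We compare $R$ with the following kernel on $(\Gamma,\nu)$:
\begin{align*}
 R_\nu:=\sum_{l\ge1}(e^{l/d}-1)R^{(l)},\qquad
 R^{(l)}(x,y):=\mathbf1_{\{u(x)+u(y)=l\}}\,e(\ip xy).
\end{align*}
Write $\Gamma_j=\{x:u(x)=j\}$. By \eqref{eq:u} and Parseval's identity in
the variable $x'$,
\begin{align*}
 \|R^{(l)}\|_\square^4
 &=\sum_j\sum_{x,x'\in\Gamma_j}\nu(x)\nu(x')
   \Bigl|\sum_{y\in\Gamma_{l-j}}\nu(y)e(\ip{x-x'}y)\Bigr|^2\\
 &\le\sum_j\nu(\Gamma_j)\,\frac{e^{1-j}}Q\,Q^2
       \sum_{y\in\Gamma_{l-j}}\nu(y)^2
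 \le e^{2-l}.
\end{align*}
Since $d\ge8$, we obtain
$\|R_\nu\|_\square\le\sum_{l\ge1}(e^{l/d}-1)e^{(2-l)/4}\le C/d$.

The quantity $\|R\|_\square^4$ is an average, over quadruples of indices,
of terms of modulus at most $\Lambda^4$. All but a proportion
$Ck/n\le C\alpha^{20}$ of the quadruples consist of distinct indices
outside $[k]$. The total variation bound gives
$\EE\|R\|_\square^4\le(C/d)^4+C\Lambda^4\alpha^{20}$. As
$\Lambda\alpha=\varepsilon$ and $\alpha^3\le t(z)+1/d$ on $\mathcal Z_1$,
\begin{align*}
 \EE\|R\|_\square+\alpha^4\le C/d+2\alpha^4\le C'/d+\EE t(z)/512.
\end{align*}
We insert \eqref{eq:entropy} and Lemma~\ref{lem:contour}, with
\eqref{eq:eta}, into \eqref{eq:Gibbs}. The terms $\sum\EE u_i$ cancel, and
\begin{align}\label{eq:high}
 \log Z\le n\log Q+Cn-\frac\Delta{256}\EE t(z)-\frac\Delta2\EE\Psi.
\end{align}
This proves case (i).

\emph{Case (ii).}
The event that $z$ is well ordered has probability at least $0.97$, and it
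is invariant under permutations of the indices outside $J$. On this event
$X_L$ contains $z_i-z_{i'}$ for at least $98\%$ of the pairs of distinct
indices outside $J$. Hence $\PP(z_{n-1}-z_n\in X_L)\ge0.9$. The set $X_L$
is determined by $z_{[k]}$, so the total variation bound gives
\begin{align*}
 \EE\,\nu^{\otimes2}\{(x,x'):x-x'\in X_L\}\ge0.8.
\end{align*}
For each $x'$, \eqref{eq:u} shows that
$\nu\{x\in x'+X_L:u(x)>-L/2\}\le e^{1-L/2}\le0.1$. Therefore
$\PP(u_n\le-L/2)\ge0.7$. The proportion of indices with $u_i\le-L/2$ has
mean at least $0.6$, so its square has mean at least $1/3$. For two such
indices, $1-\rho_i\rho_j\ge1-e^{-L/d}\ge L/(2d)$. Thus
$\EE\Psi\ge L/(6d)$, and \eqref{eq:high} proves case (ii).
\end{proof}

\subsection{Small energy}
\begin{proof}[Proof of \eqref{eq:sum} for $\mathcal Z_2$]
By Lemma~\ref{lem:ordering} and symmetry, we may restrict the sum to well
ordered $z$ at the cost of a factor two. Fix such a $z\in\mathcal Z_2$ and
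write $t=t(z)$. Then $t<\alpha^3$ and $d>\alpha^{-3}$. Let $X$ be the
container $X_0$ in case (i) and $X_L$ in case (ii).

\emph{Classification of the points.}
By Markov's inequality there is an index $o$ such that the points
$x_i=z_i-z_o$ satisfy
\begin{align*}
 \avg_i\|x_i\|^2\le4t,\qquad\avg_i\|x_i\|_J^2\le400t,\qquad
 |\{i:x_i\in X\}|\ge0.96n.
\end{align*}
Indeed, each condition fails for at most a quarter of the indices. Put
\begin{align*}
 Y:=\{x:|\widehat\mu_J(x)|\ge2\alpha\}\supseteq S,\qquad
 Y^*:=\Spec_{\alpha^2/2}(Y).
\end{align*}
These sets are determined by $z_J$, and $|Y||Y^*|\le4\alpha^{-4}Q^2$. Since
$|\widehat\mu|\ge\alpha$ on $Y$, \eqref{eq:Parseval} provides an index $o'$
such that $z_i-z_{o'}\in Y^*$ for at least $\alpha^2n/2$ indices $i$.

We partition $[n]\setminus J$ into five sets. First let
\begin{align*}
 P:=\{i\notin J:x_i\notin Y\},\qquad D:=\{i\notin J:x_i\in Y\setminus S\}.
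\end{align*}
Then $|P|+|D|\le Ctn\le C\alpha^3n$. Since $m\le\alpha^{20}n$, we can
choose a set $D^*$ of $|D|$ further indices with $z_i-z_{o'}\in Y^*$. Among
the remaining indices, let $I_1$ consist of those with $x_i\in X$, and let
$I_2$ consist of the others. Thus $x_i\in S$ for $i\in I_2$, and
$|I_1|-|I_2|\ge n/2$.

Fix $z_J$, the indices $o,o'$, the points $z_o,z_{o'}$ and the partition.
The number of configurations with these data is at most
\begin{align}
 &Q^{2|P|}(|Y||Y^*|)^{|D|}|X|^{|I_1|}|S|^{|I_2|}\notag\\
 &\qquad\le4^n\alpha^{-4|D|}Q^{n-m+|P|}(|X|/Q)^{|I_1|-|I_2|}.\label{eq:low count}
\end{align}

\emph{The radii.}
Take $\rho_i=\sqrt\Lambda$ for $i\in P$ and $\rho_i=1$ otherwise. Fix
$a\in\TT^n$, and write $\mathcal E=\mathcal E(a)$ and
$\beta_j=\ip{z_o}{z_j}+a_j$. Then $\theta_{ij}=\ip{x_i}{z_j}+\beta_j+a_i$,
and for every $i$,
\begin{align*}
 \beta_j-\beta_{j'}=\theta_{ij}-\theta_{ij'}-\ip{x_i}{z_j-z_{j'}}.
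\end{align*}
Averaging over $i,j,j'$ and using \eqref{eq:energy}, we find
$\avg_{j,j'}\omega(\beta_j-\beta_{j'})\le3(2\mathcal E+4t)\le C\mathcal E$.
The left side is the variance of $e(\beta_j)$ for uniform $j$. Hence
\begin{align*}
 \bigl|\avg_je(\theta_{ij})\bigr|\le|\widehat\mu(x_i)|+C\sqrt{\mathcal E}
 \le3\alpha+C\sqrt{\mathcal E}\qquad(i\in P).
\end{align*}
Let $\zeta=|P|/n$, so that $\zeta\le Ct\le C\min(\alpha^3,\mathcal E)$. We
have
\begin{align*}
 \rho_i\rho_j-1=(\sqrt\Lambda-1)(\mathbf1_P(i)+\mathbf1_P(j))
            +(\sqrt\Lambda-1)^2\mathbf1_P(i)\mathbf1_P(j).
\end{align*}
Together with \eqref{eq:parameters} and
$\zeta\sqrt{\mathcal E}\le C\alpha\mathcal E$, this gives
\begin{align*}
 \mathcal F(a)\ge\mathcal E-C\Lambda\zeta(\alpha+\sqrt{\mathcal E}+\zeta)
       -2\zeta\alpha^4\ge(1-C\varepsilon)\mathcal E\ge\mathcal E/4.
\end{align*}
Lemma~\ref{lem:contour} with $\eta=0$ yields
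$W(z)\le C^nQ^{-2|P|}e^{-\Delta t/128}$. Next,
$\Phi(z_J)\le100\sigma m^2t\le\Delta t/512$ by \eqref{eq:parameters}. Also
$4|D|\log(1/\alpha)\le Ctn\log(1/\alpha)\le\Delta t/512$, because
$d>\alpha^{-3}$. Consequently,
\begin{align}\label{eq:low weight}
 W(z)\le C^nQ^{-2|P|}\alpha^{4|D|}e^{-\Phi(z_J)}e^{-\Delta t/256}.
\end{align}

In case (i) we have $\Delta t\ge Ln/4$ and $|X|/Q\le2$. In case (ii) we
have $|X|/Q\le e^{-L}$. In either case \eqref{eq:low count} and
\eqref{eq:low weight} bound the total weight of the configurations with the
fixed data by $C^nQ^{n-m}e^{-\Phi(z_J)}e^{-cLn}$. There are at most
$n^2Q^45^n\le C^n$ choices of the data other than $z_J$. Summing over $z_J$
by Theorem~\ref{thm:count} completes the proof of Theorem~\ref{thm:sum}.
\end{proof}

Case (i) with $L=0$, combined with \eqref{eq:moments}, gives
\begin{align}\label{eq:crude}
 \EE N^r\le e^{C_{\ref{thm:sum}}n}
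 \qquad\text{if }8\le d\le(n-1)/2\text{ and }q^r\le b^{\kappa(r)d}.
\end{align}
The constant in this bound does not depend on $r$.

\section{Almost constant vectors}\label{sec:sparse}
\begin{proposition}\label{prop:sparse}
For every $K\ge1$ there are $d_{\ref{prop:sparse}}$ and
$\kappa_{\ref{prop:sparse}}>0$, depending only on $K$, such that
$\EE|\mathcal K\cap\mathcal S_{Kb}|\le3$ whenever
$d_{\ref{prop:sparse}}\le d\le(n-1)/2$,
$q\le b^{\kappa_{\ref{prop:sparse}}d}$ and $\lambda\not\equiv d\pmod q$.
\end{proposition}

Call a nonempty set $F\subseteq[n]$ \emph{bad} if no vertex outside $F$ has
exactly one edge to $F$, or if every vertex outside $F$ has an edge to $F$.
Write a vector of $\mathcal K$ as $v_0\mathbf1+w$ with $\supp w=F$. Then
\begin{align}\label{eq:row}
 (d-\lambda)v_0+\sum_{i\in F}(A_n)_{ji}w_i=0\qquad(j\notin F).
\end{align}
Suppose $\lambda\not\equiv d\pmod q$. If some $j\notin F$ has no edge to
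$F$, then $v_0=0$; this is always so when $(d+1)|F|<n$. Once $v_0=0$, no
$j\notin F$ can have exactly one edge to $F$. Thus either the vector is
zero or $F$ is bad. Lemma~\ref{lem:bad} bounds the probability of the
latter event.

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
By Lemma~\ref{lem:bad}(i), there is an absolute $\delta\in(0,1/400]$ such
that
\begin{align}\label{eq:bad}
 \PP(F\text{ is bad})\le(f/b)^{fd/4}\qquad(1\le f=|F|\le\delta b).
\end{align}
We choose a large $r=r(K)$ below, and then take
$\kappa=\kappa_{\ref{prop:sparse}}\le\min\{1/16,\kappa(r)/(2r)\}$.

Let $1\le f=|F|\le\delta b$. In this range $v_0=0$. Let $N_F$ count the
vectors of $\mathcal K$ supported in $F$. We claim that
\begin{align}\label{eq:local}
 \EE\bigl[N_F\mathbf1_{\{F\text{ is bad}\}}\bigr]\le(f/b)^{fd/8}.
\end{align}
If $f\le\sqrt b$, this follows from \eqref{eq:bad} and
$N_F\le q^f\le(b/f)^{2\kappa fd}$.

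If $f>\sqrt b$, we compare with a smaller random regular graph. Put
$n'=100fd$. Then $\sqrt n\le n'\le n/4$ and $b':=(n'-1)/d\ge\sqrt b$, so
\eqref{eq:crude} holds for $G_{n',d}$. The number $N_F$ depends only on the
set $B$ of edges meeting $F$, and $B$ lies inside some vertex set
$V\supseteq F$ of size $n'$. Add the edges of $B$ one at a time and apply
Lemma~\ref{lem:switching}. The probability that $G_{n,d}$ contains $B$ is
at most $8^{fd}$ times the probability that a uniform $d$-regular graph on
$V$ contains $B$. For any such graph containing $B$, the kernel has at
least $N_F$ elements. Summing over $V$ and $B$ gives
\begin{align*}
 \EE N_F^r\le\binom n{n'}8^{fd}e^{C_{\ref{thm:sum}}n'}\le(b/f)^{C'fd}
\end{align*}
with $C'$ absolute. If $r\ge8C'+2$, H\"older's inequality and
\eqref{eq:bad} now prove \eqref{eq:local}.

Since $\binom nf\le(6db/f)^f$, the sets with $1\le|F|\le\delta b$
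contribute at most
\begin{align*}
 \sum_{f\ge1}\bigl(6d\,\delta^{d/8-1}\bigr)^f\le1
\end{align*}
when $d$ is large. Finally, let $\mathcal A$ be the event that some set $F$
with $\delta b<|F|\le Kb$ is bad. For $d$ large in terms of $K$,
Lemma~\ref{lem:bad}(ii) gives $\PP(\mathcal A)\le e^{-c'n}$ with
$c'=c'(K)>0$. By \eqref{eq:crude}, these sets contribute at most
\begin{align*}
 \EE[N\mathbf1_{\mathcal A}]
 \le\exp\bigl(C_{\ref{thm:sum}}n/r-(1-1/r)c'n\bigr)\le1
\end{align*}
for $r$ large in terms of $K$. The zero vector contributes one.
\end{proof}

\section{Proof of the main theorem}
\subsection{Large degrees}
Fix $L\ge\max\{7,C_{\ref{thm:sum}}/c_{\ref{thm:sum}}\}$ and $K=K(L)$. Set
\begin{align*}
 d_0:=\max\{500K,d_{\ref{prop:sparse}}\},\qquad
 q_{\ref{thm:moment}}:=\max\{256,e^L\},\qquad
 \kappa_{\ref{thm:moment}}:=\min\Bigl\{\kappa(1),\kappa_{\ref{prop:sparse}},
                                     \frac1{40d_0}\Bigr\}.
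\end{align*}
All these constants are absolute.

\begin{proof}[Proof of Theorem~\ref{thm:moment} for $d\ge d_0$]
The two cases of Theorem~\ref{thm:sum} together give
$\sum_{z\in\mathcal N_{Kb}}W(z)\le2q^n$. By \eqref{eq:first} and
Proposition~\ref{prop:sparse}, $\EE N\le9$.
\end{proof}

\subsection{Bounded degrees}\label{sec:bounded}
\begin{proof}[Proof of Theorem~\ref{thm:moment} for $3\le d<d_0$]
Here $q\le n^{1/40}$. We use the configuration model, a uniform perfect
matching of $D=nd$ half-edges. It is simple with probability bounded below
in terms of $d_0$, and is then uniform \cite{Bol}. It therefore suffices to
bound $\EE N$ in this model, to which $W$ now refers. Apply
\eqref{eq:first} with $f=n^{9/10}$. By \eqref{eq:row} and
Lemma~\ref{lem:bad}(i),
\begin{align*}
 \EE|\mathcal K\cap\mathcal S_f|
 \le1+\sum_{1\le j\le f}\binom njq^j\Bigl(\frac{Cj}b\Bigr)^{jd/2}
 \le1+\sum_{1\le j\le f}\bigl(C'q\,(j/n)^{1/2}\bigr)^j\le2.
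\end{align*}

Let $\nu$ be the empirical law of $z_1,\dots,z_n$ on $\Gamma=\FF_q^2$, and
put $D_x=D\nu(x)$. Below, $x$ and $x'$ range over the support of $\nu$. The
exponential generating function of perfect matchings gives
\begin{align*}
 W(z)=\frac{\prod_xD_x!}{(D-1)!!}\,\Bigl|\Bigl[\prod_xy_x^{D_x}\Bigr]
 \exp\Bigl(\frac12\sum_{x,x'}e(\ip x{x'})y_xy_{x'}\Bigr)\Bigr|.
\end{align*}
Use Cauchy's estimate with $|y_x|=\sqrt D\rho_x$, together with
$D_x!\le e\sqrt D(D_x/e)^{D_x}$ and $(D-1)!!\ge(D/e)^{D/2}$. With
$B=(e\sqrt D)^{q^2}$, we obtain
\begin{align*}
 W(z)\le B\prod_x\Bigl(\frac{\nu(x)}{\rho_x}\Bigr)^{D_x}
 \max_a\exp\Bigl(\frac D2\Bigl[\operatorname{Re}\sum_{x,x'}\rho_x\rho_{x'}
        e(\ip x{x'}+a_x+a_{x'})-1\Bigr]\Bigr).
\end{align*}
For $\rho_x=\nu(x)$, \eqref{eq:energy} gives $W(z)\le Be^{-Dt(z)/32}$. For
$\rho_x=\sqrt{\nu(x)/q}$ the double sum has modulus at most one, since the
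matrix $(q^{-1}e(\ip x{x'}))_{x,x'\in\Gamma}$ is unitary. This choice gives
$W(z)\le B(qe^{-\Ent(\nu)})^{D/2}$. The geometric mean of the two bounds,
with weights $1-2/d$ and $2/d$, is at most
\begin{align*}
 B\,q^ne^{-n\Ent(\nu)}e^{-nt(z)/32}.
\end{align*}

Call $x$ heavy if $\nu(x)\ge n^{-1/10}q^{-2}$. At most $f$ indices carry
points that are not heavy. If $z\in\mathcal N_f$, the differences of heavy
points therefore lie in neither coordinate axis, and two of them have
nonzero pairing. It follows that
$t(z)\ge(n^{-1/10}q^{-2})^4q^{-2}\ge n^{-13/20}$. There are at most
$(n+1)^{q^2}$ empirical laws, each shared by at most $e^{n\Ent(\nu)}$
configurations. Hence
\begin{align*}
 q^{-n}\sum_{z\in\mathcal N_f}W(z)
 \le\exp\bigl(Cn^{1/20}\log n-n^{7/20}/32\bigr)\le1,
\end{align*}
and \eqref{eq:first} gives $\EE N\le6$ in the configuration model.
\end{proof}

\subsection{The singularity bounds}\label{sec:end}
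\begin{proof}[Proof of Theorem~\ref{thm:corank}]
First let $d\le(n-1)/2$, and write $\kappa=\kappa_{\ref{thm:moment}}$. We
may assume $-d\le\lambda<d$. Since $b\ge2$, we have
$\binom{n-1}d\le(eb)^d\le b^{3d}$. Choose a prime
$q\in[b^{\kappa d}/2,b^{\kappa d}]$. As
$b^{\kappa d}\ge\max(2^{\kappa d},n^{\kappa/3})$, we have
$q>\max(2d,q_{\ref{thm:moment}})$ for large $n$. In particular
$\lambda\not\equiv d\pmod q$. Reduction modulo $q$ cannot increase the
rank, so Theorem~\ref{thm:moment} and Markov's inequality give
\begin{align*}
 \PP\bigl(\corank(A_n-\lambda I)\ge k\bigr)\le C_{\ref{thm:moment}}q^{-k}
 \le b^{-\kappa dk/2}\le\binom{n-1}d^{-\kappa k/6}.
\end{align*}
If $d>(n-1)/2$, the complement of $G_{n,d}$ is a uniform regular graph of
degree $d'=n-1-d\ge3$. Eigenvectors of $A_n$ for $\lambda\ne d$ are
orthogonal to $\mathbf1$. They are thus eigenvectors of the complement for
the eigenvalue $-1-\lambda\ne d'$, and the first case applies.
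\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Theorem~\ref{thm:corank} with $\lambda=0$ and $k=1$. For
the lower bound, keep $p=d/(n-1)$, now for any $d$ in \eqref{eq:range}.
The first two rows of $A_n$ coincide with probability
$\binom{n-2}dg(\mathbf s)/g(d,\dots,d)$, in the notation of
Theorem~\ref{thm:enumeration}. Here $\mathbf s$ has $d$ entries equal to
$d-2$ and $n-2-d$ entries equal to $d$. A graph with degrees $\mathbf s$
has $2d$ fewer edges and $2n-3-2d$ fewer nonedges than $G_{n,d}$. Since
$\mu^\mu(1-\mu)^{1-\mu}\ge p^\mu(1-p)^{1-\mu}$,
Theorem~\ref{thm:enumeration} gives
\begin{align*}
 \frac{g(\mathbf s)}{g(d,\dots,d)}\ge c\,p^{-2d}(1-p)^{-(2n-3-2d)}
 \binom{n-3}{d-2}^d\binom{n-3}d^{n-2-d}\binom{n-1}d^{-n}.
\end{align*}
Moreover,
\begin{align*}
 \binom{n-3}{d-2}&\ge p^2\Bigl(1-\frac1d\Bigr)\binom{n-1}d,\\
 \binom{n-3}d&\ge(1-p)^2\Bigl(1-\frac1{n-1-d}\Bigr)\binom{n-1}d.
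\end{align*}
The ratio is therefore at least $c(1-p)^{-1}\binom{n-1}d^{-2}$.
Multiplication by $\binom{n-2}d=(1-p)\binom{n-1}d$ finishes the proof.
\end{proof}

\appendix
\section{Estimates for regular graphs}
We use the following case of the enumeration formula of McKay and Wormald
\cite{MW1,MW2} and Liebenau and Wormald \cite[Corollary~1.5]{LW}.

\begin{theorem}\label{thm:enumeration}
Let $g(\mathbf s)$ be the number of simple graphs with degree sequence
$\mathbf s=(s_1,\dots,s_n)$. Suppose that the sum of the entries is even,
that any two entries differ by at most two, and that their mean $\bar s$
lies in $[1,n-2]$. Put $\mu=\bar s/(n-1)$. For large $n$, up to absolute
constant factors,
\begin{align*}
 g(\mathbf s)\asymp\bigl(\mu^\mu(1-\mu)^{1-\mu}\bigr)^{\binom n2}
                   \prod_{i=1}^n\binom{n-1}{s_i}.
\end{align*}
\end{theorem}

Equivalently, the $\PP_\mu$-probability of the degree sequence $\mathbf s$
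is comparable to $\prod_i\PP(\operatorname{Bin}(n-1,\mu)=s_i)$. If the
entries differ by at most one and $V:=\bar s(1-\mu)\ge1$, Stirling's
formula turns this into
\begin{align}\label{eq:regular}
 \PP_\mu(\text{the degree sequence is }\mathbf s)
 \asymp(2\pi V)^{-n/2}e^{O(n/V)}.
\end{align}
The next lemma is a standard application of McKay's switchings \cite{McK}.

\begin{lemma}\label{lem:switching}
Let $d\le n/100$. Let $B$ be a graph on $[n]$ with at most $nd/8$ edges and
$\PP(B\subseteq G_{n,d})>0$, and put $d_i=d-\deg_Bi$. For distinct $i,j$
with $ij\notin B$,
\begin{align*}
 \frac{d_id_j}{4nd}\le\PP(ij\in G_{n,d}\mid B\subseteq G_{n,d})
 \le\frac{2d_id_j}{nd}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal G_1$ and $\mathcal G_0$ consist of the $d$-regular graphs
containing $B$, with and without the edge $ij$. In any of these graphs, at
least $3nd/4-6d^2\ge nd/2$ oriented edges outside $B$ avoid the closed
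neighborhoods of two given vertices.

For a graph in $\mathcal G_1$, choose such an edge $xy$ for the vertices
$i,j$, and replace $ij,xy$ by $ix,jy$. Each graph in $\mathcal G_0$ arises
at most $d_id_j$ times. Hence
$|\mathcal G_1|\le2d_id_j|\mathcal G_0|/(nd)\le|\mathcal G_0|$.

For a graph in $\mathcal G_0$, choose edges $ix,jy$ outside $B$, and then
such an edge $x'y'$ for the vertices $x,y$. Replace $ix,jy,x'y'$ by
$ij,xx',yy'$. Each graph in $\mathcal G_1$ arises at most $(nd)^2$ times,
so $|\mathcal G_1|\ge d_id_j|\mathcal G_0|/(2nd)$.
\end{proof}

\begin{lemma}\label{lem:bad}
\textup{(i)} If $1\le f=|F|\le b/200$, then
$\PP(F\text{ is bad})\le(Cf/b)^{fd/2}$, both in $G_{n,d}$ and in the
configuration model.

\textup{(ii)} Fix $0<\delta<1\le K$. If $d\le(n-1)/2$ is large in terms of
$\delta$ and $K$, then with probability at least $1-e^{-c'n}$ no set $F$
with $\delta b<|F|\le Kb$ is bad in $G_{n,d}$. Here $c'=c'(\delta,K)>0$.
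\end{lemma}

\begin{proof}
(i) Some vertex outside $F$ has no edge to $F$, since $(d+1)f<n$. Reveal
the edges meeting $F$ one at a time. At each step take the first vertex of
$F$ with unrevealed edges, and reveal one of them chosen uniformly at
random. Conditional on the past, the other endpoint is any given vertex
with probability at most $2/n$. This follows from
Lemma~\ref{lem:switching} for $G_{n,d}$, and is immediate in the
configuration model. Call a step old if this endpoint lies in $F$ or was
reached earlier. Each step is old with conditional probability at most
$Cf/b$.

Suppose that $F$ is bad and spans $h$ edges. The steps revealing these
edges are old. So are at least half of the other $fd-2h$ steps, as every
outside vertex that is reached is reached at least twice. Thus at least
$fd/2$ of at most $fd$ steps are old. This has probability at most
$2^{fd}(Cf/b)^{fd/2}$.

(ii) We first note that $g(\mathbf s)$ does not decrease when a unit is
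moved from $s_i$ to $s_j$, provided $s_i\ge s_j+2$. To see this, fix the
set of the $w$ other vertices adjacent to exactly one of $i,j$, and fix all
edges except those joining this set to $\{i,j\}$. The number of completions
changes from $\binom wl$ to $\binom w{l-1}$, where $l\ge w-l+2$. For a
given sum, $g$ is therefore largest when the entries differ by at most one.

Fix $F$ with $\delta b<f=|F|\le Kb$, and condition the binomial random
graph on the edges meeting $F$. Regularity then prescribes a degree
sequence on the other $n-f$ vertices, with mean in $[d-2K,d]$. Its
probability can only increase if we balance the sequence and replace $p$ by
its density $\mu=p(1+O_K(1/d))$. By \eqref{eq:regular}, this probability is
at most $(2\pi d(1-p))^{-(n-f)/2}e^{O_K(n/d)}$. We divide by
$\PP_p(d\text{-regular})$ and use \eqref{eq:regular} again to obtain
\begin{align*}
 \PP(F\text{ is bad})\le e^{O_K(n\log d/d)}\,\PP_p(F\text{ is bad}).
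\end{align*}
Under $\PP_p$ the outside vertices have independent numbers of edges to
$F$. Each number is zero with probability $(1-p)^f\ge4^{-K}$, and is one
with probability $fp(1-p)^{f-1}\ge\delta4^{-K}$. Hence
$\PP_p(F\text{ is bad})\le2\exp(-\delta4^{-K}n/2)$. There are
$e^{O_K(n\log d/d)}$ choices of $F$, and a union bound completes the proof.
\end{proof}

\end{document}
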